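\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Castelnuovo's criterion for noncommutative surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\bB}{\mathcal{B}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\zZ}{\mathcal{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
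\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\qgr}{qgr}

\begin{document}

\begin{abstract}
We prove that an object on a noncommutative smooth proper surface
is the exceptional object of a blow-up at a point if and only if
it is a $(-1)$-curve. The surface is only assumed to be a noetherian
abelian category with Serre duality in dimension two. The blow-down
is again such a surface, and it is projective if the original one is.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Castelnuovo's criterion says that a smooth rational curve of
self-intersection $-1$ on a smooth projective surface is the exceptional
curve of the blow-up of another smooth projective surface. It reduces
the classification of surfaces to that of minimal ones.

The classification of noncommutative surfaces is a problem of
Artin~\cite{Ar}. Here a surface is an abelian category, regarded as its
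category of coherent sheaves. Van den Bergh~\cite{VdB2} constructed
blow-ups in this setting, and Chan and Nyman~\cite{CN} constructed the
fibration given by a $K$-negative curve of self-intersection zero.
Blow-downs have been constructed for several classes of surfaces, using
the special structure of each class. The classical proof depends on linear
systems and on the local ring at the image point, and neither is available
in general. The following question, whose lack of an answer is pointed
out by Rains~\cite[Section~1]{Ra1}, is the subject of this paper.

\begin{question}\label{question}
Is there an analogue of Castelnuovo's criterion which decides when a curve
on an arbitrary noncommutative smooth proper surface can be blown down?
\end{question}

\subsection{Result I: The criterion}
Let $k$ be an algebraically closed field. By a \textit{surface} $X$ we mean
a noetherian $k$-linear abelian category $\Coh(X)$, whose bounded derived
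category $D^b(X)$ is Hom-finite and has a Serre functor
$A \mapsto A\omega[2]$ with $\omega$ preserving $\Coh(X)$.
This uses only noetherianity and the first two of the six groups of axioms
in~\cite[Section~3]{CN}. The intersection number of two objects is
$M \cdot N=-\chi(M, N)$, as in~\cite{MS}.

\begin{defi}\label{def:curve}
An object $L \in \Coh(X)$ of infinite length is a $(-1)$-curve if the
following conditions hold:
\begin{itemize}
\item[(E1)] $L$ is exceptional, i.e.\ $\RHom(L, L)=k$.
\item[(E2)] For every non-zero subobject $N \subset L$, the quotient
$L/N$ has finite length and $L \cdot (L/N)=0$.
\item[(E3)] $\Hom(L\omega, L) \neq 0$.
\end{itemize}
\end{defi}

Thus $L$ is rigid with $L \cdot L=-1$, it is irreducible, and it is
$K$-negative. On a commutative surface, any line bundle on a $(-1)$-curve
satisfies these conditions. The equality in (E2) is then automatic, but a
noncommutative surface may have objects of finite length with non-zero
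intersection numbers. For the same reason a similar condition appears in
the main theorem of~\cite{CN}.

We define blow-ups by their derived categories
(cf.~Definition~\ref{def:blowup}). Namely, $X$ is a blow-up of $Y$ at $p$
with exceptional object $L$ if $D^b(Y)$ is the quotient of $D^b(X)$ by $L$,
the image of $L\omega[1]$ is $p$, and $\omega^{-1}$ is relatively ample.
Our answer to Question~\ref{question} is as follows.

\begin{thm}\label{thm:intro1}
\emph{{\bf (Theorems~\ref{thm:down} and~\ref{thm:converse})}}
Let $X$ be a surface and $L \in \Coh(X)$. Then $X$ is a blow-up of a
surface $Y$ at a point $p$, with exceptional object $L$, if and only if
$L$ is a $(-1)$-curve. In this case we have the following:
\begin{itemize}
\item The pairs $(X, L)$ and $(Y, p)$ determine each other up to
equivalence.
\item There is an equivalence $\Coh(X)/\sS_X \simeq \Coh(Y)/\sS_Y$, where
$\sS_X$ and $\sS_Y$ are the Serre subcategories generated by the objects
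$L\omega^j$ and $p\omega_Y^j$ respectively, for $j \in \mathbb{Z}$.
\end{itemize}
\end{thm}

No commutative curve on $X$, centre, or polarization is assumed,
and the characteristic of $k$ is arbitrary.

To construct $Y$, we tilt $\Coh(X)$ to a perverse heart $\pP$ in which
$L$ is simple, and divide $\pP$ by $L$. The main point is that
$L\omega[1]$ is also simple in $\pP$. So $L[1]$ is simple in a second heart
$\pP\omega^{-1}$, and the two hearts turn out to have the same quotient.
This gives Serre duality on the quotient, which is the smoothness of $Y$.
The two simplicity statements and the noetherian property of $\pP$ all
come from one inequality (\ref{key}) for the Euler form. The remaining
difficulty is to show that the quotient of $D^b(X)$ is the derived
category of its heart, which is done in Proposition~\ref{prop:real}.

\subsection{Result II: Projectivity and minimal models}
We call a surface \textit{projective} if it has an ample sequence of
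objects (cf.~Definition~\ref{def:ample}).

\begin{thm}\label{thm:intro2}
\emph{{\bf (Theorem~\ref{thm:proj}, Corollary~\ref{cor:minimal})}}
In Theorem~\ref{thm:intro1}, if $X$ is projective then so is $Y$.
Every (projective) surface whose numerical Grothendieck group has finite
rank is an iterated blow-up of a (projective) surface without
$(-1)$-curves.
\end{thm}

We also give a version for graded algebras in Proposition~\ref{prop:ring}.
In Proposition~\ref{prop:num} we obtain the criterion in its numerical
form, with the hypotheses $C \cdot C<0$ and $K \cdot C<0$.

\subsection{Relation to existing works}
Chan and Ingalls~\cite{CI} contract curves on orders over commutative
surfaces, using the log geometry of the centre. Rogalski, Sierra and
Stafford~\cite{RSS} blow down lines over elliptic algebras, which have a
central element defining an elliptic curve. Their theorem assumes neither
smoothness nor the equality in (E2), so it is not a special case of ours.
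Rains~\cite{Ra1}, \cite[Section~15.3]{Ra2} blows down $(-1)$-curves on
iterated blow-ups of quasi-ruled surfaces and planes, by rearranging the
given sequence of blow-ups. In Theorem~\ref{thm:intro1} nothing is known
in advance about the structure of $X$.

Our definition of a blow-up is modelled on the description of Van den
Bergh's blow-up by its derived category and t-structure
in~\cite[Section~4]{Ra1}. We do not prove that every point of every surface
can be blown up. Nor do we discuss whether the further axioms of~\cite{CN},
such as the existence of Hilbert schemes, pass to $Y$.

The work closest in method is~\cite{VdB1}, where, for a blow-up $X \to Y$
of commutative surfaces, $\Coh(Y)$ is recovered from $\Coh(X)$ and the
exceptional object. There the existence of $Y$ is given. In the commutative
case $\pP$ and $\pP\omega^{-1}$ are the perverse hearts of
Bridgeland~\cite{Br} and Van den Bergh~\cite{VdB3}. The vanishing of
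$\Hom(L, A[i])$ for $i \ge 2$ and $A$ in such a heart, which we use in
Proposition~\ref{prop:heart}, appears for commutative surfaces in
Toda~\cite[Section~3.3]{To}. General results on induced t-structures on
semiorthogonal components are found in~\cite{KLP}.

\subsection{Plan of the paper}
Section~\ref{sec:back} contains preliminaries and the definition of a
blow-up. In Section~\ref{sec:per} we study the perverse heart of a
$(-1)$-curve. The two directions of Theorem~\ref{thm:intro1} are proved in
Sections~\ref{sec:down} and~\ref{sec:converse}, and
Theorem~\ref{thm:intro2} in Section~\ref{sec:proj}.

\subsection{Notation and convention}
Categories and functors are $k$-linear, and $\Coh(X)$ is essentially small.
Autoequivalences are written on the right. We write $\hom$, $\ext^i$ for
the dimensions of $\Hom$, $\Ext^i$, and $\chi=\sum (-1)^i \ext^i$.
The extension closure of a set of objects $\sS$ is $\langle \sS \rangle$.
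The non-positive part of the t-structure with heart $\qQ$ is
$\qQ^{\le 0}$. Given $L \in \Coh(X)$, we always set
\begin{align*}
L_j=L\omega^j, \quad j \in \mathbb{Z}.
\end{align*}

\section{Background on exceptional objects}\label{sec:back}
In this section $X$ is a surface and $L \in \Coh(X)$ is exceptional.
By Serre duality, $\Ext^i$ vanishes on $\Coh(X)$ for $i>2$, and
\begin{align}\label{LL1}
\RHom(L, L_1)=k[-2].
\end{align}

\subsection{The quotient category}
Let $\lL \subset D^b(X)$ be the triangulated subcategory generated by $L$,
and
\begin{align*}
\pi \colon D^b(X) \to \dD=D^b(X)/\lL
\end{align*}
the quotient functor. Since $\lL$ is admissible~\cite{BK}, $\pi$ has fully
faithful left and right adjoints $\pi^{\ast}$, $\pi^{!}$, with images
${}^{\perp}\lL$, $\lL^{\perp}$. They fit into distinguished triangles
\begin{align}
\label{tri:1}
&\pi^{\ast}\pi A \to A \to \RHom(A, L)^{\vee} \otimes L, \\
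\label{tri:2}
&\RHom(L, A) \otimes L \to A \to \pi^{!}\pi A.
\end{align}
By Serre duality $\omega$ takes ${}^{\perp}\lL$ onto $\lL^{\perp}$.
So there is an autoequivalence $\omega_Y$ of $\dD$ with
\begin{align}\label{serre}
(\pi^{\ast}B)\omega \cong \pi^{!}(B\omega_Y).
\end{align}
By adjunction, $\omega_Y[2]$ is a Serre functor of $\dD$.

\subsection{Hearts}
We often use that an inclusion between hearts of bounded t-structures is an
equality.

\begin{lem}\label{lem:descend}
Let $\qQ \subset D^b(X)$ be the heart of a bounded t-structure in which a
shift $M$ of $L$ is a simple object. Then $\pi \qQ$ is the heart of a
bounded t-structure on $\dD$, for which $\pi$ is t-exact. If $A \in \qQ$ is
simple and $A \not\cong M$, then $\pi A$ is simple.
\end{lem}
\begin{proof}
For $A \in \qQ^{\le 0}$, the last term of (\ref{tri:1}) is
$\bigoplus_{i \ge 0}\Hom(A, M[i])^{\vee} \otimes M[i]$.
The map from $A$ to it is surjective on $\hH^0_{\qQ}$, because $M$ is simple
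with $\End(M)=k$. Hence $\pi^{\ast}\pi A \in \qQ^{\le 0}$. By adjunction the
images of the two halves of the t-structure are orthogonal, and truncation
triangles in $\dD$ are given by applying $\pi$.

Let $A \not\cong M$ be simple and $0 \neq B \subset \pi A$. The adjoint map
$\hH^0_{\qQ}(\pi^{\ast}B) \to A$ is non-zero, hence surjective.
Applying $\pi$ gives $B=\pi A$.
\end{proof}

Let $\bB \subset \dD$ be the heart of a bounded t-structure. The inclusion
extends to a realization functor $D^b(\bB) \to \dD$, which is defined on the
natural dg enhancements. Indeed $\bB$ is quasi-equivalent to the truncation
$\tau_{\le 0}$ of the dg subcategory on its objects, and the induced functor
on bounded complexes kills acyclic ones. We use the following criterion.

\begin{prop}\label{prop:BBD}
\emph{(\cite[3.1.16]{BBD}, \cite[Section~2]{CHZ})}
The realization functor is an equivalence if, for all $B, B' \in \bB$ and
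$n \ge 2$, every morphism $B \to B'[n]$ in $\dD$ becomes zero after
composition with some surjection $B'' \to B$ in $\bB$.
\end{prop}

\subsection{Blow-ups}
A \textit{point} of a surface $Y$ is a simple object $p \in \Coh(Y)$ with
$\chi(p, p\omega_Y^j)=0$ for all $j \in \mathbb{Z}$.

\begin{defi}\label{def:blowup}
A blow-up of a surface $Y$ at a point $p$ consists of a surface $X$, an
exceptional object $L \in \Coh(X)$, and an equivalence
$D^b(X)/\lL \simeq D^b(Y)$ defined on the dg enhancements, such that
\begin{itemize}
\item[(B1)] $\pi L_1[1] \cong p$.
\item[(B2)] For any $F \in \Coh(X)$, we have
$\pi(F\omega^{-n}) \in \Coh(Y)$ for $n \gg 0$.
\end{itemize}
\end{defi}

For a usual blow-up $f \colon X \to Y$ with exceptional curve $E$, these
conditions hold with $\pi=\mathbf{R}f_{\ast}$ and $L=\oO_E(-1)$.
By the next proposition, they characterize it.

\begin{prop}\label{prop:unique}
A blow-up of $Y$ at $p$ is unique up to equivalence.
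\end{prop}
\begin{proof}
The category $D^b(X)$ is generated by $L$ and $\pi^{\ast}D^b(Y)$.
We have $\RHom(\pi^{\ast}B, L)=0$, and functorially in $B$,
\begin{align*}
\Hom(L, \pi^{\ast}B) \cong \Hom(B, p[1])^{\vee}
\cong \Hom(p\omega_Y^{-1}[-1], B).
\end{align*}
By the Yoneda lemma, the dg module $\RHom(L, \pi^{\ast}(-))$ is
quasi-isomorphic to the one corepresented by $p\omega_Y^{-1}[-1]$.
So $(Y, p)$ determines $D^b(X)$, $L$ and $\pi$, and therefore also $\omega$.

It remains to see that an object $A$ with $\pi(A\omega^{-n}) \in \Coh(Y)$
for $n \gg 0$ lies in $\Coh(X)$. By (B2), the cohomology objects of
$\pi(A\omega^{-n})$ are $\pi(\hH^i(A)\omega^{-n})$ for $n \gg 0$.
So for $i \neq 0$, the object $\hH^i(A)$ is a direct sum of copies of $L_n$,
and also of $L_{n+1}$. It vanishes by (\ref{LL1}).
\end{proof}

\section{The perverse heart of a $(-1)$-curve}\label{sec:per}
Throughout this section and the next, $L$ is a $(-1)$-curve on a
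surface $X$.

\subsection{Subobjects of $L$}
By (E2), $L$ has no non-zero subobject of finite length. Hence every
non-zero map from a subobject of $L_i$ to $L_j$ is injective.
We also note that
\begin{align}\label{embed}
\Hom(N, L_1) \neq 0 \quad \mbox{ for } \ 0 \neq N \subsetneq L.
\end{align}
Indeed $\chi(L, N)=1$ and $\Hom(L, N)=0$ by (E1) and (E2), so
$\Ext^2(L, N) \neq 0$. These two facts do not use (E3).

\begin{lem}\label{lem:sub}
(i) Every non-zero proper subobject of $L$ is isomorphic to $L_j$ for some
$j \ge 1$.

(ii) We have $\Hom(L_i, L_j) \neq 0$ if and only if $i \ge j$.

(iii) We have $\chi(L_i, L_j)=1$ for all $i, j \in \mathbb{Z}$.
\end{lem}
\begin{proof}
By (E3) and (\ref{LL1}) there is a strictly decreasing chain
$L \supset L_1 \supset L_2 \supset \cdots$. Together with $\End(L)=k$, this
gives (ii).

Let $0 \neq N \subsetneq L$. The spaces $\Hom(N, L_j)$ form a decreasing
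chain in the finite dimensional space $\Hom(N, L)$. Their intersection is
zero, since the image of a non-zero map has finite colength. So there is a
largest $j$ with $\Hom(N, L_j) \neq 0$, and $j \ge 1$ by (\ref{embed}).
A non-zero map $N \to L_j$ is injective. It is surjective by (\ref{embed})
applied to $L_j$ and the maximality of $j$. This proves (i).

For $j \ge i$, (iii) follows from (E2). For $j<i$, use
$\chi(L_i, L_j)=\chi(L_j, L_{i+1})$.
\end{proof}

If $F \in \Coh(X)$ has a filtration with factors among the $L_j$, then the
number of factors is
\begin{align*}
r(F)=\chi(L, F)=\chi(F, L_1).
\end{align*}
Since $\Ext^2(F, L_1)$ is dual to $\Hom(L, F)$, we obtain the inequality
\begin{align}\label{key}
r(F) \le \hom(F, L_1)+\hom(L, F).
\end{align}

\subsection{The torsion pair}
We set
\begin{align*}
\tT=\{ T \in \Coh(X) : \Hom(T, L_1)=0\}, \quad
\fF=\langle L_j : j \ge 1 \rangle.
\end{align*}
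Note that $L_j \in \tT$ for $j \le 0$.

\begin{lem}\label{lem:torsion}
The pair $(\tT, \fF)$ is a torsion pair on $\Coh(X)$. For any
$F \in \Coh(X)$, we have $F\omega^{-n} \in \tT$ for $n \gg 0$.
\end{lem}
\begin{proof}
Since $L_j \subset L_1$ for $j \ge 1$, we have $\Hom(\tT, \fF)=0$.
The category $\tT$ is closed under quotients and extensions, and $\Coh(X)$
is noetherian. So it is enough to show that an object $G$ without non-zero
subobjects in $\tT$ lies in $\fF$. If $G \neq 0$, there is a non-zero map
$G \to L_1$. By Lemma~\ref{lem:sub} it gives an exact sequence
\begin{align*}
0 \to G' \to G \to L_j \to 0, \quad j \ge 1.
\end{align*}
We have $\chi(L, G')=\chi(L, G)-1$, and $\ext^1(L, G') \le \ext^1(L, G)$
because $\Hom(L, L_j)=0$. Repeat this with $G'$. At each step
$\chi(L, -)$ drops by one, while it stays at least $-\ext^1(L, G)$.
So we reach the zero object, and $G \in \fF$.

The last statement holds for objects of $\tT$, as
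$\tT\omega^{-1} \subset \tT$, and for each $L_j$. Hence it holds in general.
\end{proof}

\begin{defi}
We define $\pP=\langle \fF[1], \tT \rangle \subset D^b(X)$.
\end{defi}
By~\cite{HRS}, this is the heart of a bounded t-structure.

\begin{prop}\label{prop:simple}
The objects $L$ and $L_1[1]$ are simple in $\pP$.
\end{prop}
\begin{proof}
Let $0 \to A \to L \to C \to 0$ be exact in $\pP$ with $A \neq 0$.
Then $A \in \tT$. The map $A \to L$ is surjective in $\Coh(X)$, since proper
subobjects of $L$ lie in $\fF$. Its kernel is $F=\hH^{-1}(C) \in \fF$.
We have $\Hom(A, L_1)=0$, and $\hom(L, A) \le 1$ as $\Hom(L, F)=0$.
Now (\ref{key}) gives $r(F)+1=r(A) \le 1$. So $F=0$ and $A=L$.

Let $0 \to A \to L_1[1] \to C \to 0$ be exact in $\pP$ with $C \neq 0$.
Then $C=F[1]$ with $F \in \fF$, and the map $L_1 \to F$ is non-zero with
cokernel $\hH^0(A) \in \tT$. Hence $\hom(F, L_1) \le 1$, and (\ref{key})
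gives $F \cong L_j$ for some $j \ge 1$. By Lemma~\ref{lem:sub} (ii) we have
$j=1$. So $L_1 \to F$ is an isomorphism and $A=0$.
\end{proof}

\begin{prop}\label{prop:noether}
The abelian category $\pP$ is noetherian.
\end{prop}
\begin{proof}
Take a sequence of surjections
$A_1 \twoheadrightarrow A_2 \twoheadrightarrow \cdots$ in $\pP$.
We may assume that they induce isomorphisms on $\hH^0$. Then the objects
$F_i=\hH^{-1}(A_i)$ form a sequence
\begin{align}\label{seq}
F_1 \to F_2 \to \cdots
\end{align}
in $\fF$ whose maps have cokernels in $\tT$. We show that in any such
sequence almost all maps are isomorphisms.

The maps $\Hom(F_{i+1}, L_1) \to \Hom(F_i, L_1)$ are injective, so we may
assume that they are bijective. By (\ref{key}) the numbers $r(F_i)$ are
bounded, and we use induction on their maximum. If $\Hom(F_i, L_1)=0$, then
all $F_i$ vanish. Otherwise choose compatible non-zero maps $F_i \to L_1$.
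Their images increase, so we may assume that they are all equal.
Let $F_i'$ be the kernels. Then $F_i' \in \fF$ and $r(F_i')=r(F_i)-1$.
The map $F_i' \to F_{i+1}'$ has the same kernel and cokernel as the
corresponding map in (\ref{seq}), so the induction hypothesis applies.
\end{proof}

\section{Blowing down}\label{sec:down}

\subsection{The heart on the quotient}
By Proposition~\ref{prop:simple} and Lemma~\ref{lem:descend}, we have the
heart of a bounded t-structure and a simple object in it,
\begin{align*}
\bB=\pi\pP \subset \dD, \quad p=\pi L_1[1] \in \bB.
\end{align*}

\begin{prop}\label{prop:heart}
We have $\pi(\pP\omega^{-1})=\bB$ and $\pi^{!}\bB \subset \pP$.
The category $\bB$ is noetherian, and $\bB\omega_Y=\bB$.
\end{prop}
\begin{proof}
The object $L[1]$ is simple in $\pP\omega^{-1}$, so $\pi(\pP\omega^{-1})$
is also the heart of a bounded t-structure. It contains $\pi\fF[1]$, since
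$\fF \subset \fF\omega^{-1}$. For $T \in \tT$, take the exact sequence
\begin{align*}
0 \to T' \to T \to F \to 0, \quad
T' \in \tT\omega^{-1}, \ F \in \fF\omega^{-1}.
\end{align*}
Then $F$ is filtered by objects $L_j$ with $j \ge 0$, and $F \in \tT$.
By (\ref{key}) we have $\hom(L, F) \ge r(F)$, which forces all the factors
to be $L$. So $\pi T \cong \pi T'$. This shows
$\bB \subset \pi(\pP\omega^{-1})$, hence the equality.

For $A \in \pP$, the space $\Hom(L, A[i])$ is dual to
$\Hom(A, L_1[1][1-i])$, so it vanishes for $i \ge 2$. The map
$\Hom(L, A) \otimes L \to A$ is injective in $\pP$, as $L$ is simple.
Therefore (\ref{tri:2}) shows $\pi^{!}\pi A \in \pP$. Thus
$\pi^{!} \colon \bB \to \pP$ is exact and fully faithful, and $\bB$ is
noetherian by Proposition~\ref{prop:noether}.

Finally, for $B \in \bB$ the isomorphism (\ref{serre}) gives
\begin{align*}
B\omega_Y^{-1} \cong \pi\left((\pi^{!}B)\omega^{-1}\right)
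\in \pi(\pP\omega^{-1})=\bB.
\end{align*}
So the heart $\bB\omega_Y^{-1}$ is contained in $\bB$, and they are equal.
\end{proof}

In particular $\Hom(B, B'[i])=0$ for $B, B' \in \bB$ and $i>2$.

\subsection{The image of the curve}
Let $\sS_Y \subset \bB$ be the category of finite length objects whose
composition factors are of the form $p\omega_Y^j$. For $F \in \Coh(X)$ with
$\tT$-part $T \subset F$, the object $\pi F$ has cohomology only in degrees
zero and one, namely
\begin{align*}
f_{\ast}F=\pi T, \quad f_{\ast}^1 F=\pi(F/T)[1].
\end{align*}
A short exact sequence in $\Coh(X)$ gives a six term exact sequence of
these objects. We also set $\delta_j=[L_j]-[L_{j+1}]$ in the Grothendieck
group of $X$.

\begin{lem}\label{lem:point}
(i) The cohomology objects of $\pi L_j$ lie in $\sS_Y$. In particular
$f_{\ast}^1 F \in \sS_Y$ for any $F \in \Coh(X)$.

(ii) The classes of $\pi^{\ast}(p\omega_Y^j)$ and $\pi^{!}(p\omega_Y^j)$ are
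both $\delta_j$, and $\chi(p, p\omega_Y^j)=0$.
\end{lem}
\begin{proof}
Twisting (\ref{tri:1}) by $\omega$ and applying $\pi$, we obtain the
distinguished triangle
\begin{align}\label{tri:3}
(\pi A)\omega_Y \to \pi(A\omega) \to \RHom(A, L)^{\vee} \otimes p[-1].
\end{align}
So $\pi A$ has cohomology in $\sS_Y$ if and only if $\pi(A\omega)$ does.
Since $\pi L=0$, (i) follows.

By Lemma~\ref{lem:sub} (iii), we have
$\chi(\delta_j, L_i)=\chi(L_i, \delta_j)=0$. As $\pi\delta_0=[p]$, the
triangle (\ref{tri:3}) gives $\pi\delta_j=[p\omega_Y^j]$. Then (\ref{tri:1})
and (\ref{tri:2}) give the first claim of (ii), and
$\chi(p, p\omega_Y^j)=\chi(\delta_0, \delta_j)=0$.
\end{proof}

\begin{lem}\label{lem:birat}
The functor $f_{\ast}$ has the left adjoint $f^{\ast}=\hH^0\pi^{\ast}$, and
they induce an equivalence $\Coh(X)/\sS_X \simeq \bB/\sS_Y$.
\end{lem}
\begin{proof}
By (\ref{serre}) and Proposition~\ref{prop:heart}, we have
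$\pi^{\ast}\bB \subset \pP\omega^{-1}$. This gives the adjunction, and shows
$\hH^{-1}(\pi^{\ast}B) \in \sS_X$ for $B \in \bB$. Together with
Lemma~\ref{lem:point} (i), it follows that
\begin{align*}
f_{\ast} \colon \Coh(X) \to \bB/\sS_Y, \quad
f^{\ast} \colon \bB \to \Coh(X)/\sS_X
\end{align*}
are exact. The first one kills each $L_j$. The object $\pi^{\ast}p$ differs
from $L_1[1]$ by an object of $\lL$, and $\pi^{\ast}(B\omega_Y)$ differs from
$(\pi^{\ast}B)\omega$ by an object of $\lL$. So the second one kills each
$p\omega_Y^j$, and both functors descend to the quotients.

For $F \in \Coh(X)$ with $\tT$-part $T$, the counit is the composition
$\hH^0(\pi^{\ast}\pi T) \to T \to F$. It is an isomorphism modulo $\sS_X$ by
(\ref{tri:1}). The cone of the map $B \to \pi f^{\ast}B$ is
$\pi\hH^{-1}(\pi^{\ast}B)[2]$, so the unit is an isomorphism modulo $\sS_Y$.
\end{proof}

\subsection{Construction of the blow-down}
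We need one more fact in order to regard $\bB$ as a surface.

\begin{prop}\label{prop:real}
The realization functor $D^b(\bB) \to \dD$ is an equivalence.
\end{prop}

We prove it in Subsection~\ref{subsec:real}, and first draw the conclusion.

\begin{thm}\label{thm:down}
Let $L$ be a $(-1)$-curve on a surface $X$. Then $\Coh(Y)=\bB$ defines a
surface $Y$, the object $p$ is a point of $Y$, and $X$ is the blow-up of $Y$
at $p$ with exceptional object $L$. Moreover we have
$\Coh(X)/\sS_X \simeq \Coh(Y)/\sS_Y$.
\end{thm}
\begin{proof}
By Propositions~\ref{prop:heart} and~\ref{prop:real}, $Y$ is a surface with
$D^b(Y) \simeq \dD$. The object $p$ is a point by Lemma~\ref{lem:point}.
The condition (B1) holds by definition, and (B2) by
Lemma~\ref{lem:torsion}. The last statement is Lemma~\ref{lem:birat}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}\label{subsec:real}
\begin{proof}
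We check the condition of Proposition~\ref{prop:BBD}. Only $n=2$ has to be
considered. For $B, C \in \bB$, an element of $\Hom(B, C\omega_Y[2])$ is
killed by a surjection onto $B$ if and only if it is a product of two
classes of degree one, and this holds if and only if it is killed by an
injection from $C\omega_Y$. Such elements form a subspace, as one sees by
taking fibre products of surjections. Let
\begin{align*}
I(C, B) \subset \Hom(C, B)
\end{align*}
be its annihilator under Serre duality. Since the duality is functorial,
$I(C, B)$ has two descriptions:
\begin{itemize}
\item It consists of the maps which lift along every surjection
$B'' \to B$.
\item It consists of the maps which extend along every injection
$C \to C''$.
\end{itemize}
We have to show that $I(C, B)=0$.

\textit{Step 1. We may assume that $B$ is simple.}
Suppose that $0 \neq u \in I(C, B)$. The category of ind-objects of $\bB$ is
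a locally noetherian Grothendieck category, whose noetherian objects are
those of $\bB$. Embed $C$ into an injective object $J$ of it, and write $J$
as the filtered union of its noetherian subobjects $C_{\alpha} \supset C$.
The extensions of $u$ to $C_{\alpha}$ form a non-empty affine space of finite
dimension. A filtered inverse limit of such spaces is non-empty, so $u$
extends to $J \to B$. The image of this map has a simple quotient $s$.
For large $\alpha$ the map $C_{\alpha} \to J \to s$ is non-zero, and it
extends along every injection because $J$ is injective.
Hence $I(C_{\alpha}, s) \neq 0$.

\textit{Step 2. The case $B=p\omega_Y^j$.}
We may assume $B=p$. For each $n \ge 1$ there is an object
$U_n \in \langle p \rangle$ of length $n$ with $\Hom(U_n, p)=k$. Indeed, take
$U_1=p$. Given $U_n$, the equality $\chi(U_n, p)=0$ shows
$\Ext^1(U_n, p) \neq 0$, and a non-split extension gives $U_{n+1}$.
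Note that $U_n$ has a unique maximal subobject.

Suppose that $0 \neq u \in I(C, p)$. It lifts along $U_n \to p$, and the
lift $C \to U_n$ is surjective. Put $C_0=C$, and let $C_{m+1}$ be the
intersection of the kernels of all maps $C_m \to p$. Each $C/C_m$ has finite
length. If $\Hom(C_m, p)=0$, then every $U_n$ is a quotient of $C/C_m$,
which is impossible. So each $C_m$ has a surjection onto $p$.

Since $\End(C)$ is finite dimensional, there is $m$ with
$\Hom(C, C_m)=\Hom(C, C_{m+1})$. Lift $u$ along a surjection $C_m \to p$.
The lift has image in $C_{m+1}$, so $u=0$. This is a contradiction.

\textit{Step 3. The case that $B$ is simple and $B \notin \sS_Y$.}
Write $B=\pi A$ with $A \in \pP$. The subobject $\pi\hH^{-1}(A)[1]$ of $B$
lies in $\sS_Y$, so it is zero. Hence $B \cong \pi T$ for
$T=\hH^0(A) \in \tT$. For any surjection $G \to T$ in $\Coh(X)$, with
kernel $K$, the map
\begin{align}\label{surj}
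f_{\ast}G \to f_{\ast}T=B
\end{align}
is surjective, because its cokernel embeds into $f_{\ast}^1K \in \sS_Y$.

Take $B' \in \bB$ and $\xi \in \Hom(B, B'[2])$. Since $\pi^{!}B' \in \pP$
and $\Ext^3$ vanishes on $\Coh(X)$, the map
\begin{align*}
\Hom(\pi G, B'[2])=\Hom(G, \pi^{!}B'[2]) \to \Ext^2(G, \hH^0(\pi^{!}B'))
\end{align*}
is injective for all $G \in \Coh(X)$. For $G=T$ the image of $\xi$ is a
Yoneda extension in $\Coh(X)$, so it is killed by some surjection
$G \to T$. Then $\xi$ is killed by $\pi G \to B$, hence by the
surjection (\ref{surj}).
\end{proof}

\section{Exceptional objects of blow-ups}\label{sec:converse}
In this section we prove the other direction of Theorem~\ref{thm:intro1}.
Let $X$ be a blow-up of $Y$ at $p$ with exceptional object $L$.

\subsection{Glued t-structures}
Let $M$ be $L$ or $L[1]$. By the gluing theorem~\cite[1.4.10]{BBD}, there is
a bounded t-structure on $D^b(X)$ with non-positive and non-negative parts
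\begin{align*}
&\{ A : \pi A \in D^{\le 0}(Y), \ \Hom(A, M[i])=0 \mbox{ for } i<0\}, \\
&\{ A : \pi A \in D^{\ge 0}(Y), \ \Hom(M, A[i])=0 \mbox{ for } i<0\}.
\end{align*}
The object $M$ is simple in its heart. We denote the heart by $\pP_0$ for
$M=L$, and by $\pP_{-1}$ for $M=L[1]$.

\begin{lem}\label{lem:glue}
We have $\pP_{-1}\omega=\pP_0$.
\end{lem}
\begin{proof}
For $B \in \Coh(Y)$, Serre duality, (B1) and the triangle (\ref{tri:2}) for
$A=\pi^{\ast}B$ give
\begin{align*}
\Hom(L[1], \pi^{\ast}B[i]) &\cong \Hom(B, p[2-i])^{\vee}, \\
\Hom(\pi^{!}B, L[i]) &\cong \Hom(B, p[i]).
\end{align*}
Both vanish for $i<0$, so $\pi^{\ast}B \in \pP_{-1}$ and
$\pi^{!}B \in \pP_0$. Next, by (\ref{LL1}) and $L, L_1 \in \Coh(X)$, there
are no morphisms of degree $\le 0$ between $L$ and $L_1[1]$ in either
direction. Since $\pi L_1[1]=p$ is simple, $L_1[1]$ is a simple object
of $\pP_0$.

For $A \in \pP_{-1}$ and $B=\pi A$, there is an exact sequence in $\pP_{-1}$
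\begin{align*}
0 \to L[1]^{\oplus a} \to \pi^{\ast}B \to A \to L[1]^{\oplus b} \to 0.
\end{align*}
By (\ref{serre}), the twist of its first map is a map
$L_1[1]^{\oplus a} \to \pi^{!}(B\omega_Y)$ in $\pP_0$. Its $a$ components are
linearly independent and $L_1[1]$ is simple, so it is injective.
Therefore $A\omega \in \pP_0$.
\end{proof}

We set $\pP_n=\pP_0\omega^n$. Comparing the definitions of $\pP_{-1}$ and
$\pP_0$ and twisting by $\omega^n$, we obtain the following:
\begin{itemize}
\item[(a)] $\pP_{n-1}^{\le 0} \subset \pP_n^{\le 0}$. The object $L_n$ is
simple in $\pP_n$, and $L_n[1]$ is simple in $\pP_{n-1}$.
\item[(b)] If $A \in \pP_{n-1}$ and $\Hom(L_n[1], A)=0$, then $A \in \pP_n$.
\item[(c)] If $A \in \pP_n$ and $\Hom(A, L_n)=0$, then $A \in \pP_{n-1}$.
\end{itemize}
By (a), we have
\begin{align}\label{vanish}
\Hom(L, L_n)=0, \quad n \ge 1.
\end{align}
By (B2), any $F \in \Coh(X)$ lies in $\pP_n$ for $n \gg 0$. So (c) implies
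\begin{align}\label{inP}
F \in \pP_0 \quad \mbox{ if } \ \Hom(F, L_n)=0 \mbox{ for all } n \ge 1.
\end{align}

\begin{lem}\label{lem:filt}
For $0 \neq N \subsetneq L$ in $\Coh(X)$, we have $N[1] \in \pP_0$ and
$N \in \langle L_j : j \ge 1 \rangle$.
\end{lem}
\begin{proof}
By (\ref{vanish}) and (\ref{inP}), we have $L/N \in \pP_0$. The non-zero map
$L \to L/N$ is injective in $\pP_0$, so its cone $A_0=N[1]$ lies in $\pP_0$.
Given $A_{n-1} \in \pP_{n-1}$, let $A_n$ be the cokernel in $\pP_{n-1}$ of the
injection
\begin{align*}
\Hom(L_n[1], A_{n-1}) \otimes L_n[1] \to A_{n-1}.
\end{align*}
As $L_n$ is exceptional, (b) gives $A_n \in \pP_n$. We obtain distinguished
triangles
\begin{align*}
F_n \to N \to A_n[-1], \quad F_n \in \langle L_1, \ldots, L_n \rangle.
\end{align*}
For $n \gg 0$, both $F_n$ and $N$ lie in $\pP_n^{\le 0}$, and hence so does
$A_n[-1]$. This forces $A_n=0$.
\end{proof}

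\subsection{Necessity of the criterion}
\begin{thm}\label{thm:converse}
The exceptional object $L$ of a blow-up $X$ of $Y$ at $p$ is a
$(-1)$-curve, and $(Y, p)$ is the pair constructed from $(X, L)$ in
Theorem~\ref{thm:down}.
\end{thm}
\begin{proof}
Let $\delta_j$ be the class of $\pi^{\ast}(p\omega_Y^j)$. We have
\begin{align*}
\chi(L, \delta_j)=\chi(\delta_j, L_1)=-\chi(p\omega_Y^j, p)=0.
\end{align*}
So $\delta_j$ is also the class of $\pi^{!}(p\omega_Y^j)$, and
$\delta_j\omega=\delta_{j+1}$ by (\ref{serre}). The triangle (\ref{tri:2})
for $A=L_1$ gives $[L_1]=[L]-\delta_0$. It follows that
$\chi(L, L_j)=1$ for all $j \in \mathbb{Z}$.

Let $0 \neq N \subsetneq L$. We claim that the filtration of $N$ in
Lemma~\ref{lem:filt} has only one factor. Otherwise there is an injection
$L_j \to L$ whose cokernel contains a twist of $L$. It gives a chain
\begin{align*}
L \supset L_j \supset L_{2j} \supset \cdots
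\end{align*}
all of whose factors contain a twist of $L$. But the noetherian object $L$
has an ordinal Krull dimension, and almost all factors of a descending chain
in $L$ have smaller Krull dimension~\cite{GR}. This proves the claim.

Thus $N \cong L_j$ with $j \ge 1$, and $\chi(L, L/N)=0$. The index $j$ is
determined by $N$, by (\ref{vanish}). Applying the claim to the twists of
$L$, we see that it strictly increases along strictly decreasing chains of
subobjects. So $L/N$ has length at most $j$, and (E2) holds.

We have $\chi(L_1, L)=1$, and $\Ext^2(L_1, L)=\Hom(L, L_2)^{\vee}=0$.
So there is a non-zero map $L_1 \to L$, which is (E3). If its kernel were
non-zero, then $\chi(L, -)$ would take the value one on its kernel, its image
and $L_1$, contradicting additivity. So it is injective, and it is not an
isomorphism by (\ref{LL1}). Hence $L$ has infinite length.

Finally $\tT \subset \pP_0$ by (\ref{inP}), and $\fF[1] \subset \pP_0$ by
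Lemma~\ref{lem:filt}. Therefore $\pP=\pP_0$ and $\Coh(Y)=\pi\pP=\bB$.
\end{proof}

Theorem~\ref{thm:intro1} follows from Theorem~\ref{thm:down},
Theorem~\ref{thm:converse} and Proposition~\ref{prop:unique}.

\section{Projectivity and minimal models}\label{sec:proj}

\subsection{Ample sequences}
We use the following cohomological form of the ampleness conditions
in~\cite{AZ}, \cite{Po}.

\begin{defi}\label{def:ample}
A sequence $(O_n)_{n \ge 0}$ in $\Coh(X)$ is ample if, for any
$F \in \Coh(X)$, the following conditions hold:
\begin{itemize}
\item $\Ext^i(O_n, F)=0$ for $i>0$ and $n \gg 0$.
\item For every $m$, the object $F$ is a quotient of a finite direct sum of
objects $O_n$ with $n \ge m$.
\end{itemize}
\end{defi}

\begin{thm}\label{thm:proj}
In the situation of Theorem~\ref{thm:down}, if $(O_n)$ is ample on $X$,
then $(f_{\ast}O_n)$ is ample on $Y$.
\end{thm}
\begin{proof}
Put $G_n=f_{\ast}O_n$ and $R_n=f_{\ast}^1O_n$. For $B \in \Coh(Y)$, the
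triangle $G_n \to \pi O_n \to R_n[-1]$ gives the exact sequence
\begin{align*}
\Hom(O_n, \pi^{!}B[i]) \to \Ext^i(G_n, B) \to \Ext^{i+2}(R_n, B).
\end{align*}
For $i>0$ the right term is zero. The left term is zero for $n \gg 0$, as
$\pi^{!}B$ has cohomology in degrees $-1$ and $0$. This proves the first
condition.

We claim that for simple $s \in \Coh(Y)$, we have $\Hom(G_n, s) \neq 0$ for
infinitely many $n$. If $s \notin \sS_Y$, this follows from the surjection
(\ref{surj}), taking for $G$ a direct sum of objects $O_n$ with $n$ large.
Let $s=p\omega_Y^j$. By Lemma~\ref{lem:point} we have $\chi(R_n, s)=0$, and
for $n \gg 0$,
\begin{align*}
\hom(G_n, s)=\chi(\pi O_n, s)=\chi(O_n, \delta_j)=\hom(O_n, L_j/L_{j+1}).
\end{align*}
This is positive for infinitely many $n$.

Now fix $B$ and $m$, and let $B' \subset B$ be the sum of the images of all
maps $G_n \to B$ with $n \ge m$. It is a finite sum, since $B$ is noetherian.
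If $B' \neq B$, take a simple quotient $s$ of $B/B'$, and let $K$ be the kernel
of $B \to s$. There is $n \ge m$ with $\Ext^1(G_n, K)=0$ and a non-zero map
$G_n \to s$. This map lifts to $B$, contradicting the definition of $B'$.
\end{proof}

If $X$ comes from a graded algebra, then so does $Y$, under the following
conditions. In the commutative case they hold for $O=\oO_X$, $L=\oO_E(-1)$
and the twist $\sigma$ by any ample line bundle.

\begin{prop}\label{prop:ring}
In the situation of Theorem~\ref{thm:down}, suppose that $(O\sigma^{-n})$ is
ample for an object $O$ and an autoequivalence $\sigma$ of $\Coh(X)$.
Suppose also that $L\sigma \cong L_{-d}$ for some $d \ge 1$, and that
$\Ext^i(O, L_j)=0$ for $i>0$ and $j \le 0$. Then there is an autoequivalence
$\tau$ of $\Coh(Y)$ such that, for $G=f_{\ast}O$, the algebra
\begin{align*}
R=\bigoplus_{n \ge 0}\Hom(G, G\tau^n)
\end{align*}
is right noetherian and $\Coh(Y) \simeq \qgr R$.
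\end{prop}
\begin{proof}
For $A=O\omega^m$ with $m \ge 0$, the last term of (\ref{tri:3}) is a direct
sum of copies of $p[-1]$. Taking $\hH^0$, we obtain
$f_{\ast}(O\omega^m) \cong G\omega_Y^m$ by induction on $m$.

Autoequivalences commute with Serre functors. So $\rho=\sigma\omega^d$ fixes
each $L_j$ and preserves $\pP$. It induces an autoequivalence $\rho_Y$ of
$\Coh(Y)$ compatible with $f_{\ast}$. For $\tau=\rho_Y\omega_Y^{-d}$, we have
\begin{align*}
f_{\ast}(O\sigma^{-n}) \cong f_{\ast}(O\omega^{nd})\rho_Y^{-n}
\cong G\tau^{-n}.
\end{align*}
This sequence is ample by Theorem~\ref{thm:proj}. By~\cite[Theorem~4.5]{AZ},
a Hom-finite noetherian abelian category with an ample sequence
$(G\tau^{-n})$ is equivalent to $\qgr R$, the category of finitely generated
graded $R$-modules modulo torsion, and $R$ is right noetherian.
\end{proof}

\subsection{Minimal models}
The numerical Grothendieck group $N(X)$ is the quotient of $K_0(X)$ by the
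kernel of $\chi$.

\begin{cor}\label{cor:minimal}
If $N(X)$ has finite rank, then $X$ is an iterated blow-up of a surface
without $(-1)$-curves, which is projective if $X$ is.
\end{cor}
\begin{proof}
In Theorem~\ref{thm:down} we have $N(X) \cong \mathbb{Z} \oplus N(Y)$.
So any sequence of blow-downs terminates. Projectivity is preserved by
Theorem~\ref{thm:proj}.
\end{proof}

\subsection{The numerical criterion}
Let $\zZ \subset \Coh(X)$ be an $\omega$-invariant Serre subcategory
consisting of finite length objects. Let $h \colon K_0(X) \to \mathbb{Z}$ be
a homomorphism with $h(Q\omega)=h(Q)>0$ for non-zero $Q \in \zZ$. We call an
object $C$ of infinite length an \textit{irreducible curve} if $C/N \in \zZ$
for all $0 \neq N \subset C$, and set
\begin{align*}
K \cdot C=h(C\omega)-h(C).
\end{align*}
On a commutative surface one takes the zero dimensional sheaves for $\zZ$,
and $h=\chi(\oO_X, -)$.

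\begin{prop}\label{prop:num}
Let $C$ be an irreducible curve with $C \cdot (C/N)=0$ for all
$0 \neq N \subset C$. If $C \cdot C<0$ and $K \cdot C<0$, then $C$ is a
$(-1)$-curve, and so it can be blown down.
\end{prop}
\begin{proof}
As in Section~\ref{sec:per}, a non-zero map from a subobject of
$C\omega^i$ to $C\omega^j$ is injective, and its cokernel lies in $\zZ$.
So $\End(C)$ is a finite dimensional domain, hence equal to $k$. Also
$\Hom(C, C\omega)=0$, since $h(C\omega)<h(C)$. Thus
$0<\chi(C, C)=1-\ext^1(C, C)$, which gives (E1). The condition (E2) is
assumed, so (\ref{embed}) holds for $C$.

Take $0 \neq N \subsetneq C$. It embeds into $C\omega$, so $[C\omega]-[C]$ is
a difference of classes of objects of $\zZ$. Hence
$h(C\omega^j)=h(C)+j(K \cdot C)$, which is less than $h(N)$ for $j \gg 0$.
So there is a largest $j \ge 1$ with $\Hom(N, C\omega^j) \neq 0$, and
$N \cong C\omega^j$ by (\ref{embed}).

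In particular there is a smallest $i \ge 1$ with
$\Hom(C\omega^i, C) \neq 0$. Since $h(C\omega^i)<h(C)$, such a map identifies
$C\omega^i$ with a proper subobject of $C$. Then (\ref{embed}) gives
$\Hom(C\omega^{i-1}, C) \neq 0$. So $i=1$, which is (E3).
\end{proof}

\end{document}
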